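\documentclass[oneside,reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ld}{\lambda}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The uniformly loaded actuator disc]{The free boundary problem for a uniformly loaded actuator disc}
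\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper deals with the steady axisymmetric flow of an ideal incompressible fluid through a disc carrying a constant pressure jump, which is the Rankine--Froude model of a propeller or a wind turbine. For every propeller load, and for every turbine load with thrust coefficient less than one, we construct a weak solution of the Euler equations which is irrotational off a rectifiable vortex sheet issuing from the rim. Far downstream the sheet is a $C^{1,\alpha}$ graph and tends to a cylinder. The relations of momentum theory hold exactly, and in particular the Betz value $16/27$ is attained. We also prove that the winding number of the sheet is unbounded at the rim.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the steady Euler system with a force concentrated on a disc,
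\begin{equation}\label{euler}
\begin{cases}
\Div(\bu\otimes\bu)+\nabla p=Te_1\,\mathcal H^2\lfloor\mathcal D&\text{in }\R^3,\\
\Div\bu=0&\text{in }\R^3,\\
\bu\to e_1&\text{upstream}.
\end{cases}
\end{equation}
Here $\mathcal D$ is the unit disc centred at the origin and normal to $e_1$, and the {\it load} $T\ne0$ is a constant. The disc represents a propeller if $T>0$, and a turbine with thrust coefficient $-2T$ if $T<0$. The fluid which has crossed the disc is separated from the rest by a vortex sheet attached to the rim. This sheet is a free boundary, across which $|\bu|^2$ jumps by $2T$.

The model goes back to Rankine \cite{Ra} and Froude \cite{Fr}. If a flow exists and its wake becomes a parallel jet, then the jet has the speed
\[
W=\sqrt{1+2T},
\]
and the balance of momentum shows that the mean velocity on the disc is $(1+W)/2$. From this Betz \cite{Be} obtained the bound $16/27$ for the power coefficient of a turbine. Spalart \cite{Sp} explained why these relations are exact within the steady inviscid model. All of these arguments take the existence of the flow for granted.

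The nonlinear problem was formulated by Wu \cite{Wu}. It was studied numerically by Greenberg and Powers \cite{GP}, and by Conway \cite{Co} for non-uniform loads; see the monograph \cite{vK} for a survey. The main obstacle is the rim. Schmidt and Sparenberg \cite{SS} found a local solution in which the sheet is a logarithmic spiral, and Spalart \cite{Sp} conjectured that the sheet begins with a $45^\circ$ spiral. To our knowledge, the existence of the slipstream has not been proved for any $T\ne0$, however small.

On the other hand, Alt, Caffarelli and Friedman \cite{ACF1,ACF2} constructed flows with a jump of the Bernoulli constant by minimization. Their jets leave a solid wall, and their free boundaries are graphs. Thin ring-shaped sheets were obtained by a perturbation argument in \cite{MS}. In \eqref{euler} there is no wall, and we shall see that the sheet is never a graph near the rim. It is therefore not a regular perturbation of a cylinder.

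Our first result is the existence of the flow in the whole range $T>-\frac12$ in which $W$ is positive, together with Froude's relation and the regularity of the far wake (Theorem \ref{main}). Our second result is the qualitative part of the spiral conjecture: the winding number of the sheet is unbounded at the rim (Theorem \ref{rim}).

We look for the sheet as a trajectory of the velocity field which it induces. We smooth the Biot--Savart kernel as in the vortex blob method \cite{LX}, stop the trajectory at a finite time, and apply the Leray--Schauder theorem \cite{LS}. The smoothing is removed by the symmetrization of Delort \cite{De} and Schochet \cite{Sc}. The main work lies in a priori estimates which allow the curve to wind. Our smoothing preserves the sign of the vorticity and an inequality for the Legendre function $Q_{1/2}$, and this keeps the trajectory from closing up. The maximum principle then controls the region where the winding number has the wrong value. Three momentum identities show that the flux stays close to Froude's value along the continuation.

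\section{The actuator disc problem}

\subsection{Statement of the problem and main results}

Let $\Pi=\{X=(x,y):y>0\}$ be the meridian half-plane. We write
\[
\s=y^2/2,\qquad dX=dxdy,\qquad dV=y\,dX=dx\,d\s,\qquad A=(0,1),\qquad S_c=\{c\}\times[0,1].
\]
A stream function $\psi$ determines the axial and radial velocities and the vorticity by
\[
\bu=(u,v)=y^{-1}(\psi_y,-\psi_x),\qquad v_x-u_y=\cL\psi:=-\Div(y^{-1}\nabla\psi).
\]

Let $Z(t)=(x(t),y(t))$, $0\le t\le\tau$, be a rectifiable curve in $\Pi$ with $Z(0)=A$. Its image is always denoted by $\Gamma$. We close it by going vertically from $Z(\tau)$ to the axis, along the axis to the origin, and along $S_0$ to $A$. Let $N$ be the clockwise winding number of this closed curve. If $\tau=\infty$ and $x(t)\to+\infty$, then $N$ is the limit for finite $\tau$, which is locally stationary. When $\Gamma$ is a graph, $N$ is the characteristic function of the wake. We also set
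\begin{equation}\label{mu}
\mu=T\int_0^\tau\delta_{Z(t)}\,dt.
\end{equation}

\begin{definition}\label{def}
{\bf (A slipstream flow.)} A pair $(\psi,Z)$ is called a slipstream flow with load $T$ if the following conditions hold.

(1) $Z\in H^1_{loc}([0,\infty);\Pi)$, $Z(0)=A$, and $x(t)\to+\infty$, $y(t)\to h>0$ as $t\to\infty$.

(2) $\psi\in C(\overline\Pi)$ vanishes on the axis and equals a constant $m$ on $\Gamma$. Moreover, $\cL\psi=\mu$ with $\tau=\infty$.

(3) $\bu\in L^2_{loc}(\R^3)$, and \eqref{euler} holds in the sense of distributions with
\begin{equation}\label{p}
p=TN+\tfrac12(1-|\bu|^2).
\end{equation}

(4) $\bu\to e_1$ as $\dist(X,\Gamma)\to\infty$. As $x\to+\infty$, $\bu\to We_1$ locally uniformly in $0<y<h$, and $\bu\to e_1$ locally uniformly in $y>h$.
\end{definition}

\begin{remark}
The velocity is analytic and irrotational off $\Gamma$. On a smooth arc of $\Gamma$ which is traversed once, (2) and (3) are the classical conditions. The velocity is tangent, the pressure is continuous, $|\bu|^2$ jumps by $2T$, and $\dot Z$ is the mean of the two one-sided velocities.
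\end{remark}

\begin{theorem}\label{main}
For every $T>-\frac12$, $T\ne0$, there exists a slipstream flow with the following properties.

(1) The flux through the disc and the radius of the far wake are
\[
2\pi m=\pi\,\frac{1+W}{2},\qquad h=\Big(\frac{1+W}{2W}\Big)^{1/2}.
\]

(2) $Z$ is a locally uniform limit of smooth simple curves, and $\int_\Pi v^2dV<\infty$.

(3) For large $x$, $\Gamma$ is a $C^{1,\alpha}$ graph $y=k(x)$ with $k\to h$ and $k'\to0$. There $\psi$ is $C^{1,\alpha}$ up to $\Gamma$ from both sides.
\end{theorem}

\begin{remark}
The power taken from this flow is $-2\pi mT$. Dividing by $\pi/2$ gives the power coefficient $\frac12(1-W^2)(1+W)$. It equals $16/27$ at $T=-4/9$. Thus the Betz value is attained by an exact solution of \eqref{euler}.
\end{remark}

\begin{theorem}\label{rim}
For every slipstream flow with $T\neq0$, the winding number $N$ is unbounded in every neighbourhood of $A$.
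\end{theorem}

\begin{remark}
In particular, $\Gamma$ cannot be a simple curve with a tangent at $A$. We do not prove that the pitch of the spiral is $45^\circ$, or that the flow is unique. In the bounded region left over by Theorem \ref{main}(3), the sheet is shown to have finite length, but we do not prove that it is smooth or that it does not touch itself.
\end{remark}

\subsection{Reformulation in the meridian plane}

Put $\phi=\psi-\s$, $a=u-1$ and $\bw=(a,v)$. For a vector field $\zeta$ define
\[
\cB(\bw,\zeta)=\int_\Pi\Big[av\Big(\p_y\zeta_2-\p_x\zeta_1-\frac{\zeta_2}y\Big)+\frac{a^2-v^2}2(\p_y\zeta_1+\p_x\zeta_2)+\frac{v^2\zeta_1}y\Big]dX.
\]
If $\psi$ is smooth and $\zeta$ has compact support, an integration by parts gives
\begin{equation}\label{B}
\cB(\bw,\zeta)=\int(\cL\psi)\,\bw\cdot\zeta\,dX.
\end{equation}
Green's formula says that the integral of $\zeta$ along the closed curve is $\int N(\p_y\zeta_1-\p_x\zeta_2)dX$. We test \eqref{euler} with $y^{-1}(-\zeta_2,\zeta_1)$ and use this formula. Given \eqref{p} and $\cL\psi=\mu$, we find that the momentum equation off the axis is equivalent to
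\begin{equation}\label{E}
T\int_0^\tau\zeta(Z)\cdot\dot Z\,dt=\int\zeta_1\,d\mu+\cB(\bw,\zeta)\qquad\text{for all }\zeta\in C_c^\infty(\Pi;\R^2),
\end{equation}
with $\tau=\infty$. Near the axis the flow is potential and $N=I_{\{x>0\}}$, so that \eqref{euler} holds there automatically.

Let $\varrho$ be the hyperbolic distance in $\Pi$. The Green function of $\cL$ is
\[
G(X,X')=\sqrt{yy'}\,g(z),\qquad g=\frac{Q_{1/2}}{2\pi},\qquad z=\cosh\varrho=1+\frac{|X-X'|^2}{2yy'}.
\]
The function $g$ is positive and decreasing, $g=-\frac1{2\pi}\log\varrho+O(1)$ as $\varrho\to0$, and $g=O(z^{-3/2})$ at infinity. Legendre's equation and the recurrence $(z^2-1)Q_{1/2}'=\frac32(Q_{3/2}-zQ_{1/2})$, with $Q_{3/2}>0$, give
\begin{equation}\label{leg}
((z^2-1)g')'=\tfrac34g,\qquad 0\le-(z^2-1)g'\le\tfrac32zg.
\end{equation}

We shall use the following standard facts.

\begin{lemma}\label{holder}
(1) Let $f$ be continuous in $\overline{B_r(X_0)}$, $r\le y_0/2$. Suppose that $\cL f=0$ off a compact set on which $|f|\le\e$, and that this set contains a continuum joining $X_0$ to $\p B_r(X_0)$. Then
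\[
|f(X)|\le\e+C(|X-X_0|/r)^\gamma\sup|f|,
\]
with absolute constants $C,\gamma>0$.

(2) Let $\psi_j\in C(\Pi)\cap H^1_{loc}(\Pi)$ be locally uniformly bounded. Suppose that $\psi_j=m_j$ on closed connected sets $\Gamma_j$, that $\cL\psi_j=0$ off $\Gamma_j$, that $m_j\to m$, and that $\inf_j\operatorname{diam}\Gamma_j>0$. Then a subsequence converges locally uniformly and strongly in $H^1_{loc}(\Pi)$.
\end{lemma}

\begin{proof}
A plane continuum has relative capacity bounded below at every scale, so (1) is the Wiener estimate \cite[Chapter 6]{HKM}. With interior estimates it gives the uniform convergence in (2). Every continuous $\psi\in H^1_{loc}$ with $\cL\psi=0$ in $\{\psi\ne m\}$ satisfies
\begin{equation}\label{cacc}
\int y^{-1}\nabla\psi\cdot\nabla\big(\eta(\psi-m)\big)dX=0,\qquad\eta\in C_c^\infty(\Pi).
\end{equation}
This bounds $\psi_j$ in $H^1_{loc}$. Applied to $\psi_j$ and to the limit, it shows that the local energies converge.
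\end{proof}

\section{The regularized problem}

Fix $T_*>-\frac12$, $T_*\ne0$. We speak of the {\it propeller case} if $T_*>0$ and of the {\it turbine case} if $T_*<0$. In Sections 3 and 4, $T$ lies in the closed interval between $0$ and $T_*$, and $1\le\tau<\infty$. Constants $C,c>0$ depend only on $T_*$, unless a subscript indicates otherwise. Set
\[
m_1=\tfrac18,\qquad m_2=1+\sqrt{1+2T_*},\qquad\tau_*=\min\{\tau,1/|T|\}.
\]

\subsection{The smoothed kernel}

Let $\Theta$ be smooth, concave and nondecreasing, with $\Theta(t)=t$ for $t\le0$ and $\Theta$ constant for $t\ge1$. For large $n$ put
\[
g_n=\Theta_n(g),\qquad\Theta_n(t)=n+\Theta(t-n),\qquad G_n=\sqrt{yy'}\,g_n(z).
\]
Then $G_n$ is smooth and symmetric. It equals $G$ for $\varrho\ge\e_n$, where $g(\cosh\e_n)=n$. We have $0\le t\Theta_n'\le\Theta_n\le t$ for $t\ge0$, and $\cL(\sqrt yf)=y^{-5/2}(-y^2\Delta f+\frac34f)$. Hence \eqref{leg} implies
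\begin{equation}\label{ker}
0<G_n\le G,\qquad\cL G_n(\cdot,X')\ge0,\qquad0\le-(z^2-1)g_n'\le\tfrac32zg_n.
\end{equation}
Moreover, $|\p_\varrho\log g_n|$ is bounded for $\varrho\ge\frac12$, is at most $C/(\varrho|\log\varrho|)$ for $\varrho\le\frac12$, and vanishes for $\varrho\le c\e_n$. Therefore, uniformly as $n\to\infty$,
\begin{equation}\label{ratio}
G_n(X,X')=(1+o(1))\,G_n(X_0,X')\qquad\text{if }\varrho(X,X_0)\le\e_n.
\end{equation}

\medskip
{\bf The regularized problem $(P_{T,\tau,n})$.} Find $Z\in C^1([0,\tau];\Pi)$ such that
\[
Z(0)=A,\qquad\dot Z=\bu(Z),\qquad\psi=\s+T\int_0^\tau G_n(\cdot,Z(t))\,dt.
\]
For a solution, $\psi$ equals a constant $m$ on $\Gamma$. We call the solution {\it admissible} if $Z$ is injective and $m_1\le m\le m_2$.

\begin{lemma}\label{basic}
Every solution with $m_1\le m\le m_2$ satisfies $Z(\tau)=(L,1)$, where
\begin{equation}\label{L}
L\ge\int_0^\tau\min\{1,m/\s(t)\}\,dt>0.
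\end{equation}
In the propeller case $L\ge\tau$. Furthermore,
\begin{equation}\label{height}
c(1+|T|\tau)^{-1}\le y(t)\le C(1+|T|\tau).
\end{equation}
\end{lemma}

\begin{proof}
Since $\dot\s=-\psi_x$ and $\p_xG_n$ is antisymmetric in $(X,X')$, we have $y(\tau)=1$. Next, $\dot x=\p_\s\psi$, and so $L=\tau+\frac T2\iint(\p_\s+\p_{\s'})G_n\,dtdt'$. A computation gives
\[
(\p_\s+\p_{\s'})G_n=\sqrt{yy'}\Big(\frac1{y^2}+\frac1{y'^2}\Big)\Big[\frac{g_n}2-g_n'\Big(z-\frac{2yy'}{y^2+y'^2}\Big)\Big].
\]
As $z^{-1}\le2yy'/(y^2+y'^2)\le1$, it follows from \eqref{ker} that this expression lies between $0$ and $(1/\s+1/\s')G_n$. For $T\ge0$ we obtain $L\ge\tau$. For $T<0$ we have $|T|\int G_n\,dt'=\s-m$ on $\Gamma$, and we obtain $L\ge\tau-\int(1-m/\s)dt$.

Suppose now that $\Gamma$ takes every height $y\in[R,2R]$. Since $G\le Cy\big(1+\log^+\frac y{|y-y'|}\big)$, for each such $y$ we have
\[
|m-\s|\le C|T|\,y\int_0^\tau\Big(1+\log^+\frac y{|y-y(t)|}\Big)dt.
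\]
Averaging gives $\fint_R^{2R}|m-\s|\,dy\le CR|T|\tau$. The left side is at least $cR^2$ for large $R$, and at least $c$ for small $R$. Since $y(0)=1$, this proves \eqref{height}.
\end{proof}

The function $\phi$ vanishes on the axis and at infinity, and $\cL\phi$ is supported within hyperbolic distance $\e_n$ of $\Gamma$. Thus \eqref{ratio} and the maximum principle give
\begin{equation}\label{sup}
\sup_\Pi|\phi|\le2\max_\Gamma|m-\s|.
\end{equation}

\subsection{Estimates for the length}

Let $Z$ be admissible. Then $\dot Z\neq0$, because $Z$ is a nonconstant trajectory. Define $U=m-\psi$ in the propeller case and $U=\psi-m$ in the turbine case. In both cases $\cL U\le0$. In the propeller case $U\le m-\s$, and $U>0$ just to the right of the oriented curve. In the turbine case $U\le\s-m$, and $U>0$ just to its left. We call this the {\it positive side} of $\Gamma$.

\begin{lemma}\label{flux}
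Let $O\subset\Pi$ be open, let $P$ be a union of components of $O\cap\{U>0\}$, and put $\tilde U=UI_P$. Let $J$ be the set of $t$ for which $Z(t)\in O$ and the positive side at $Z(t)$ lies in $P$. Then $\cL\tilde U\le0$ in $O$, and the following hold.

(1) If $B_{y_0/2}(X_0)\subset O$, then
\[
\int_{J\cap\{Z\in B_{y_0/4}(X_0)\}}|\dot Z|^2dt\le\frac C{y_0}\sup_{B_{y_0/2}(X_0)}\tilde U.
\]

(2) Let $O=\Pi\cap\{x_1<x<x_2\}$. Suppose that $\tilde U\le K$, and that $\tilde U$ vanishes near the axis and for $y\ge K$. If $l=\min\{x_0-x_1,x_2-x_0\}\ge2$, then, with $\kappa=\pi/(4K)$,
\[
\int_{J\cap\{|x-x_0|\le1\}}\s|\dot Z|^2dt\le C_Ke^{-\kappa l}.
\]

(3) In the propeller case, $\int_{\{|x-x_0|\le1\}}\s|\dot Z|^2dt\le C$ for every $x_0$.
\end{lemma}

\begin{proof}
The function $\tilde U$ is locally Lipschitz and nonnegative, and it is a subsolution where it is positive. Hence $-\cL\tilde U$ is a nonnegative measure in $O$. Its restriction to $Z(J)$ is $y^{-1}|\nabla U|\,ds=|\dot Z|^2dt$. Testing with a cutoff function gives (1).

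The function $\sin(\kappa y+\frac\pi4)e^{\pm\kappa x}$ is a supersolution for $0<y<K$. Under the assumptions of (2), comparison gives $\tilde U\le2K(e^{-\kappa(x-x_1)}+e^{-\kappa(x_2-x)})$. We now test with $\s\eta(x)$, where $\eta$ is a cutoff function, and use $-\cL(\s\eta)=y\eta''/2$.

For (3) we use the same test function and $\tilde U=U^+$. The result is $m\int\eta\,dx+\frac12\int U^+\eta''dV$, where the first term comes from the axis. This is bounded.
\end{proof}

To pass to lengths we need bounds for the time. Let $X_0\in\Gamma$. Then $G_n(X_0,\cdot)\ge cy_0$ in $B_{y_0/4}(X_0)$, and so
\begin{equation}\label{time}
|T|\,\big|\{t:Z(t)\in B_{y_0/4}(X_0)\}\big|\le C|m-\s_0|/y_0.
\end{equation}
In the propeller case $\s\le m$ on $\Gamma$. Hence $G_n((x_0,1),X')\ge c\s'$ for $X'\in\Gamma$ with $|x'-x_0|\le1$, and \eqref{sup} yields
\begin{equation}\label{time2}
\int_{\{|x-x_0|\le1\}}\s\,dt\le C\tau_*.
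\end{equation}
Finally, suppose that $K^{-1}\le y\le K$ on $\Gamma$. Covering by discs, and using Lemma \ref{flux}(1) and \eqref{time}, we find in both cases that
\begin{equation}\label{slab}
\int_{\{|x-x_0|\le1\}}\big(|\dot Z|^2+|T|\big)dt\le C_K\qquad\text{for all }x_0.
\end{equation}

\subsection{Estimate for the winding number}

Define
\[
E(x)=\begin{cases}T\int_0^\infty\max\{-N,0\}\,d\s&\text{in the propeller case},\\[2pt]
|T|\int_0^\infty\max\{N-1,0\}\,d\s&\text{in the turbine case},\end{cases}
\qquad\cE=\int_0^LE\,dx.
\]
These quantities vanish if $\Gamma$ is a graph. We also write $\delta(x)=\min\{|x|,|x-L|\}$.

\begin{lemma}\label{wind}
Every admissible solution satisfies
\begin{equation}\label{EE}
\sup_{x_0}\int_{x_0-1}^{x_0+1}E\,dx\le C,\qquad\cE\le C\min\{1,|T|\tau^{4/5}\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Gamma$ is simple, $N$ is larger by one on its right than on its left. Let $J_0$ be the set of times at which the integrand of $E$ jumps across $\Gamma$. These are the times at which the positive side has $N\le0$ in the propeller case, and $N\ge1$ in the turbine case. Since $N=0$ for large $y$, an integration by parts in $\s$ gives
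\begin{equation}\label{jump}
\int_{x_1}^{x_2}E\,dx\le|T|\int_{J_0\cap\{x_1<x<x_2\}}\s|\dot x|\,dt.
\end{equation}

{\bf Case 1. The propeller.} By Lemma \ref{flux}(3), \eqref{time2} and the Cauchy--Schwarz inequality,
\[
\int_{x_0-1}^{x_0+1}E\,dx\le CT\tau_*^{1/2}.
\]
Next take $O=\Pi\cap\{0<x<L\}$ and $P=O\cap\{U>0,\ N\le0\}$. In $O$ we have $N=1$ near the axis, so Lemma \ref{flux}(2) applies. For $2\le x_0\le L-2$ it improves the last bound by the factor $e^{-c\delta(x_0)}$. Summing gives $\cE\le CT\tau_*^{1/2}$, which implies \eqref{EE}.

{\bf Case 2. The turbine.} Take $O=\Pi\setminus(S_0\cup S_L)$ and $P=O\cap\{U>0,\ N\ge1\}$. Then $J$ may replace $J_0$ in \eqref{jump}. The function $\tilde U$ has bounded support, vanishes for $y\le\frac12$, and is at most $\frac12$ at $S_0\cup S_L$. Since $y^2|X|^{-3}$ solves $\cL f=0$, comparison gives
\[
\tilde U\le y^2\big(|X|^{-3}+|X-Le_1|^{-3}\big)\le2y^2d^{-3},\qquad d=\min\{|X|,|X-Le_1|\}.
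\]

Choose a maximal family of points $X_j\in Z(J)$ at mutual hyperbolic distance at least $\frac1{10}$. The discs $B_j=B_{y_j/4}(X_j)$ cover $Z(J)$ with bounded overlap. Put $d_j=d(X_j)$. We apply Lemma \ref{flux}(1) to $\tilde U$ if $d_j\ge4$, and to $U^+\le\s$ otherwise. Since $y\ge\frac12$ on $\Gamma$, \eqref{time} shows that the time spent in $B_j$ is at most $Cy_j\tau_*$. Hence
\begin{equation}\label{ball}
\int_{J\cap\{Z\in B_j\}}|\dot Z|\,dt\le Cy_j(1+d_j)^{-3/2}\tau_*^{1/2}.
\end{equation}

If $d_j\ge4$, then $\overline{B_j}\subset O$. In this case the arc of $\Gamma$ which leads from $\p B_j$ to $X_j$ belongs to $Z(J)$, so the left side of \eqref{ball} is at least $y_j/4$. Thus $d_j\le C\tau_*^{1/3}$ for all $j$. Summing \eqref{ball}, and using this bound and \eqref{height}, we get
\[
\int_J\s|\dot Z|\,dt\le C\tau_*^{1/2}\int_{\bigcup B_j}\frac{dV}{(1+d)^{3/2}}\le C\min\big\{\tau_*,\ \tau^{1/2}(1+|T|\tau)^{3/2}\big\}.
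\]
The first term gives $\int_\R E\,dx\le C$. For the remaining bound, use the first term if $|T|\ge\tau^{-4/5}$ and the second term otherwise.
\end{proof}

\subsection{Removal of the smoothing}

\begin{proposition}\label{limit}
Fix $\tau$, and let $Z_n$ be admissible solutions of $(P_{T_n,\tau,n})$ along a sequence $n\to\infty$. Then, for a subsequence, $T_n\to T$, $m_n\to m$, and $Z_n\to Z$ uniformly and weakly in $H^1(0,\tau)$. With $\mu$ as in \eqref{mu}, the function $\psi=\s+\int G(\cdot,X')d\mu(X')$ is continuous and equals $m$ on $\Gamma$. Moreover,
\begin{equation}\label{energy}
\int_\Pi|\bw|^2dV=\int(m-\s)\,d\mu,
\end{equation}
and \eqref{E}, \eqref{sup}, \eqref{EE} and the conclusions of Lemma \ref{basic} hold.
\end{proposition}

We call such a limit a {\it finite sheet}.

\begin{proof}
{\bf Step 1.} By \eqref{height} and \eqref{slab}, the length $l_n$ of $Z_n$ satisfies
\[
l_n^2\le\tau\int_0^\tau|\dot Z_n|^2dt\le C_\tau(1+l_n).
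\]
So $Z_n$ is bounded in $H^1$, and we pass to a convergent subsequence. By \eqref{L}, the diameters of $\Gamma_n$ are bounded below. By \eqref{ratio}, $\psi_n-m_n=o(1)$ within hyperbolic distance $\e_n$ of $\Gamma_n$. Thus \eqref{sup} and Lemma \ref{holder}(1) show that a subsequence of $\psi_n$ converges locally uniformly to a continuous function which equals $m$ on $\Gamma$.

This function agrees with $\s+\int G\,d\mu$ off the null set $\Gamma$. A potential of a measure of one sign is the limit of its averages at every point, so the two agree everywhere. Consequently,
\begin{equation}\label{conv}
\iint G_n\,d\mu_nd\mu_n=\int(m_n-\s)d\mu_n\longrightarrow\int(m-\s)d\mu=\iint G\,d\mu d\mu.
\end{equation}
This gives \eqref{energy}, and it shows that $\mu$ has no atoms. Since $N_n\to N$ almost everywhere, \eqref{EE} follows from Fatou's lemma.

{\bf Step 2.} For $\zeta\in C_c^\infty(\Pi;\R^2)$, the equation for $Z_n$ gives
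\[
T_n\int_0^\tau\zeta(Z_n)\cdot\dot Z_n\,dt=\int\zeta_1\,d\mu_n+\iint K_n\,d\mu_nd\mu_n,
\]
where $K_n$ is the symmetrization in $(X,X')$ of $y^{-1}\zeta(X)\cdot(\p_yG_n,-\p_xG_n)$. Let $K$ be the same kernel formed with $G$. On compact sets we have $\nabla_Xz=O(|X-X'|)$ and $\nabla_Xz+\nabla_{X'}z=O(|X-X'|^2)$. Therefore, by \eqref{ker},
\[
|K_n|\le C_{\zeta,\tau}\big(g_n+|X-X'|^2|g_n'|\big)\le MG_n,
\]
with $M$ independent of $n$.

The kernels $MG_n\pm K_n$ are nonnegative and converge locally uniformly off the diagonal, which is null for $\mu\otimes\mu$. Thus
\[
\liminf\iint(MG_n\pm K_n)\,d\mu_nd\mu_n\ge\iint(MG\pm K)\,d\mu d\mu.
\]
With \eqref{conv}, this proves that $\iint K_n\,d\mu_nd\mu_n\to\iint K\,d\mu d\mu$.

Finally, the velocity fields of the mollifications of $\mu$ converge to $\bw$ in $L^2(dV)$. We apply the same argument to these mollifications, with the fixed kernels $G$ and $K$. In view of \eqref{B}, it gives $\iint K\,d\mu d\mu=\cB(\bw,\zeta)$. This proves \eqref{E}.
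\end{proof}

\section{Existence of the slipstream flow}

\subsection{Momentum identities}

Consider a finite sheet, and write
\[
b=W-1,\qquad a_0(x)=a(x,0),\qquad D=\int_\Pi v^2dV.
\]
Then $T=b+b^2/2$ and $c|T|\le|b|\le C|T|$. The field $\bw$ is smooth up to the axis, and $|\bw|+|X||\nabla\bw|=O(|X|^{-3})$ at infinity. Let $\zeta$ be smooth on $\overline\Pi$, with $\zeta_2=0$ on the axis and $|\nabla\zeta|=O(1+|X|)$. We split $\zeta$ into a part with compact support in $\Pi$ and a part which vanishes near $\Gamma$. Using \eqref{E} for the first part, and integrating by parts in the second, we obtain
\begin{equation}\label{E2}
T\int_0^\tau\zeta(Z)\cdot\dot Z\,dt=\int\zeta_1\,d\mu+\cB(\bw,\zeta)+\frac12\int_\R a_0^2\,\zeta_1(x,0)\,dx.
\end{equation}

\begin{lemma}\label{ident}
Every finite sheet satisfies
\begin{gather}
\tfrac32D=T(m\tau-L/2),\label{I2}\\
(bm-T/2)L\le\tfrac12D+\cE,\label{I1}\\
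\int_0^\infty a^2d\s\le C\Big(1+E(x)+\int_0^\infty v^2d\s\Big)\qquad\text{for a.e. }x.\label{a2}
\end{gather}
\end{lemma}

\begin{proof}
Take $\zeta=(0,y\eta(x))$ in \eqref{E2}, with $\eta\in C_c^\infty(\R)$. By Green's formula, the left side is $T\big(\frac12\eta(L)-\frac12\eta(0)-\int N\eta'dV\big)$. Hence
\begin{equation}\label{force}
\int_0^\infty\Big(TN+\frac{a^2-v^2}2\Big)d\s=\frac T2\,I_{(0,L)}(x)\qquad\text{for a.e. }x.
\end{equation}
The constant of integration vanishes because both sides are integrable in $x$. The choice $\zeta=(\s,0)$, together with \eqref{energy}, gives
\[
T\int N\,dV=\int\s\,d\mu+\frac12\int a^2dV=mT\tau-\frac12\int a^2dV-D.
\]
Inserting this into the integral of \eqref{force}, we obtain \eqref{I2}.

On a vertical line which meets $\Gamma$, let $s(x)$ be the value of $\s$ at the lowest point of $\Gamma$ in the propeller case, and at the highest point in the turbine case. Then $\int_0^sa\,d\s=m-s$. For $0<x<L$, the definition of $E$ gives $T\int N\,d\s\ge Ts-E$. Since $a^2/2\ge ba-b^2/2$, it follows that
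\[
\int_0^\infty\Big(TN+\frac{a^2}2\Big)d\s\ge Ts-E+b(m-s)-\frac{b^2s}2=bm-E.
\]
Combining this with \eqref{force} and integrating over $(0,L)$, we obtain \eqref{I1}.

In the propeller case, and on lines which miss $\Gamma$, \eqref{a2} is immediate from \eqref{force}. In the turbine case, \eqref{force} gives $\int a^2d\s\le\int v^2d\s+2|T|s+2E$. On the other hand, $\int a^2d\s\ge(s-m)^2/s\ge s-2m$. As $2|T|\le2|T_*|<1$, this proves \eqref{a2}.
\end{proof}

The next lemma comes from the radial component of the momentum equation.

\begin{lemma}\label{radial}
For every $\ld\ge1$ we have $T\tau\le bL+C|T|(\ld+D/\ld)$.
\end{lemma}

\begin{proof}
Let $F$ be smooth and convex, with $F(t)=t^+$ for $|t|\ge1$. Let $\rho$ be smooth, with $1\le\rho(y)\le1+y$, $\rho=1$ for $y\le1$, and $\rho=y$ for $y\ge2$. Put
\[
\Phi_0(x,y)=\ld\rho(y/\ld)\,F\Big(\frac x{\ld\rho(y/\ld)}\Big),\qquad
\Phi=x+\Big(\frac1W-1\Big)\big(\Phi_0(x,y)-\Phi_0(x-L,y)\big).
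\]
Then $\beta=\Phi_x$ lies between $1$ and $1/W$, and $\Phi_y=0$ for $y\le\ld$. Moreover,
\[
|\nabla^2\Phi|+\frac{|\Phi_y|}y\le\frac{C|T|}{\ld+y}\,I_\Sigma,\qquad\Sigma=\{\delta(x)\le\ld+y\}.
\]
Off $\Sigma$, we have $\beta=1/W$ if $0<x<L$, and $\beta=1$ otherwise.

Since $\mu=v_x-a_y$, integrations by parts give
\[
T\tau=\int a_0\,dx,\qquad\int\beta\,d\mu=\int\beta a_0\,dx-\int v\Big(\Phi_{xx}+\Phi_{yy}-\frac{\Phi_y}y\Big)dX.
\]
For the second formula we used $\int\phi_y\p_x(\Phi_y/y)dX=\int\phi_x\p_y(\Phi_y/y)dX$. Thus \eqref{E2} with $\zeta=\nabla\Phi$ yields
\begin{equation}\label{rad}
\int\beta\Big(a_0+\frac{a_0^2}2\Big)dx+\int\frac{\beta v^2}y\,dX\le\frac{TL}W+C|T|(\ld+R_1+R_2),
\end{equation}
where
\[
R_1=\frac1\ld\int_{\Sigma\cap\{y\le\ld\}}(1+|a|)|v|\,dX,\qquad R_2=\int_{\Sigma\cap\{y>\ld\}}\frac{|v|+|\bw|^2}y\,dX.
\]

We have $\beta(a_0+a_0^2/2)\ge a_0-(\beta-1)^2/(2\beta)$. Hence the first integral in \eqref{rad} is at least $T\tau-b^2L/(2W)-C|T|\ld$. Note that $(T+b^2/2)/W=b$.

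It remains to estimate $R_1$ and $R_2$. By \eqref{a2} and \eqref{EE},
\[
R_3:=\int_\Sigma\frac{|\bw|^2}{(\ld+y)^2}dV\le C\int_\R\frac{1+E(x)+\int v^2d\s}{(\ld+\delta(x))^2}dx\le C\Big(1+\frac D{\ld^2}\Big).
\]
Young's inequality gives $C|T|R_1\le\int\beta v^2y^{-1}dX+C|T|(\ld+R_3)$. Since $\int_{\Sigma\cap\{y>\ld\}}y^{-3}dX\le C/\ld$, we also have $R_2\le C(D/\ld)^{1/2}+CR_3$. The lemma follows.
\end{proof}

\begin{proposition}\label{froude}
Every finite sheet satisfies
\[
\Big|m-\frac{1+W}4\Big|\le C\tau^{-1/5},\qquad D\le C,\qquad c\le y\le C\quad\text{on }\Gamma.
\]
\end{proposition}

\begin{proof}
If $T=0$, then $\psi=\s$, so that $m=\frac12$ and $y=1$ on $\Gamma$. Let $T\ne0$. By \eqref{I2} and Lemma \ref{radial},
\[
\tfrac32D\le(bm-T/2)L+C|T|(\ld+D/\ld).
\]
We combine this with \eqref{I1}, and fix $\ld$ so large that the last term can be absorbed. This gives
\[
D+|bm-T/2|\,L\le C(\cE+|T|).
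\]
Here $T/2=b(1+W)/4$. Also $L\ge\tau/4$, by Lemma \ref{basic} if $T>0$ and by \eqref{I2} if $T<0$. So the first two assertions follow from \eqref{EE}.

Suppose that $(x_0,R)\in\Gamma$, with $R$ very large or very small. Then $\Gamma$ contains an arc which joins this point to the circle of radius $R/2$ around it. On this arc $|\phi|=|m-\s|\ge c\max\{1,R^2\}$, whereas $\phi=0$ on the axis. The lower bound for the capacity of a continuum, \eqref{a2} and \eqref{EE} now give
\[
\frac{c\max\{1,R^4\}}R\le\int_{\{|x-x_0|<2R,\ y<2R\}}\frac{|\nabla\phi|^2}y\,dX\le C(1+R).
\]
This bounds $R$ from above and from below.
\end{proof}

\subsection{Continuation in the load}

\begin{proposition}\label{exist}
For every sufficiently large $\tau$ there is a finite sheet with $T=T_*$.
\end{proposition}

\begin{proof}
The number $(1+W)/4$ lies in $[\frac14,m_2-\frac12]$. By Proposition \ref{froude}, for large $\tau$ every finite sheet has $m_1<m<m_2$. Fix such a $\tau$. By Proposition \ref{limit}, the same strict inequalities hold for all admissible solutions once $n$ is large. Fix such an $n$.

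Problem $(P_{T,\tau,n})$ is the fixed point equation for the map $Z\mapsto A+\int_0^t\bu(Z)\,dt'$. This map is compact and continuous on the closure of
\[
\mathcal O=\{Z\in C([0,\tau];\R^2):\ |x|<K,\ K^{-1}<y<K\},
\]
jointly with $T$. By \eqref{height} and the smoothness of $G_n$, we can choose $K$ so that $\mathcal O$ contains all admissible solutions. For $T=0$ the map is constant, with value $Z(t)=(t,1)$. The Leray--Schauder theorem \cite{LS} therefore gives a connected set $\mathcal C$ of solutions $(T,Z)$ which contains this one, and which reaches either $T=T_*$ or $\p\mathcal O$. It suffices to show that the admissible solutions are open and closed in $\mathcal C$.

Convergence in $\mathcal C$ implies convergence of $Z$ in $C^1$ and of $\psi$ in $C^\infty_{loc}$. Embeddings are open in $C^1$, and the inequalities for $m$ are strict. This proves openness.

A limit of admissible solutions has $Z(\tau)\ne Z(0)$, by \eqref{L}. If it were not injective, it would be a nonconstant periodic orbit with period less than $\tau$. Such an orbit is a regular closed level curve of $\psi$, and it persists under small perturbations. Nearby solutions would then be periodic with period less than $\tau$, which is a contradiction. This proves closedness.

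Thus $(P_{T_*,\tau,n})$ has an admissible solution for all large $n$, and we apply Proposition \ref{limit}.
\end{proof}

\subsection{The infinite wake}

From now on $T=T_*$. We first show that the curve cannot run far upstream.

\begin{lemma}\label{back}
There is a constant $\ell$, independent of $\tau$, such that the sheets of Proposition \ref{exist} satisfy
\[
x(t')-x(t)\ge c(t'-t)-C\quad\text{for }t<t',\qquad\int_t^{t+1}|\dot Z|^2\le C,
\]
and $N\in\{0,1\}$ for $\ell<x<L-\ell$.
\end{lemma}

\begin{proof}
It suffices to prove this for the approximating admissible solutions. By Proposition \ref{froude} their heights lie in a fixed compact subinterval of $(0,\infty)$, so \eqref{slab} holds uniformly.

Suppose that $x(t)-x(t')=2l\ge4$ for some $t<t'$. Then a subarc crosses the slab $O=\Pi\cap\{x(t')<x<x(t)\}$ from right to left and divides it into two parts. Its positive side is the upper part in the propeller case and the lower part in the turbine case. Let $P$ be the intersection of that part with $\{U>0\}$. In both cases $\tilde U$ vanishes near the axis and for $y\ge C$. We apply Lemma \ref{flux}(2) at the middle of the slab, and \eqref{slab}. The length of the subarc over the middle interval is at least $2$, so we get $2\le Ce^{-cl}$. Hence
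\begin{equation}\label{ell}
x(t')\ge x(t)-\ell\qquad\text{for }t<t'.
\end{equation}
During $[t,t']$ the curve therefore stays in $x(t)-\ell\le x\le x(t')+\ell$, and \eqref{slab} gives the first assertion. The second follows from \eqref{slab} as in Step 1 of Proposition \ref{limit}.

Let $t_1$ be the last time with $x=0$, and let $t_2$ be the first later time with $x=L$. By \eqref{ell}, only the arc $Z([t_1,t_2])$ enters $\{\ell<x<L-\ell\}$. This is a simple arc which crosses $\{0<x<L\}$ from left to right. Its intersection number with an upward vertical ray is thus $0$ or $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, except for (3)]
{\bf Step 1.} Let $\tau\to\infty$. By Lemma \ref{back}, a subsequence of the curves converges locally uniformly, and weakly in $H^1_{loc}$, to a curve $Z$ with $x(t)\ge ct-C$ and $c\le y\le C$. The bound on $x(t)$ is uniform in $\tau$. So the measures converge locally to $\mu=T\int_0^\infty\delta_{Z(t)}dt$, and their mass in each unit slab is bounded.

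By \eqref{sup} and Lemma \ref{holder}(2), the stream functions converge locally uniformly and strongly in $H^1_{loc}$. Since $G\le Cy^2y'^2|X-X'|^{-3}$, the limit is $\psi=\s+\int G\,d\mu$. It follows that $|\bw|\le C\dist(X,\Gamma)^{-2}$ far from $\Gamma$. Equation \eqref{E} passes to the limit, and hence \eqref{euler} holds. Moreover, $\phi$ is bounded, $\int v^2dV<\infty$, and $N\in\{0,1\}$ for $x>\ell$. By Proposition \ref{froude}, $\psi=m=(1+W)/4$ on $\Gamma$.

{\bf Step 2.} Let $x_j\to+\infty$. By Lemma \ref{holder}(2), a subsequence of $\psi(x+x_j,y)$ converges locally uniformly and in $H^1_{loc}$. The limit $\psi_\infty$ depends only on $\s$, because $\int v^2dV<\infty$. It vanishes at $\s=0$, and $\psi_\infty-\s$ is bounded. It is concave in $\s$ if $T>0$, and convex if $T<0$. In both cases it takes the value $m>0$ at exactly one point $\s=s$.

Therefore the translates of $\Gamma$ converge to the line $\{\s=s\}$. The translates of $N$ tend to $1$ below this line and to $0$ above it. The function $\psi_\infty$ is linear on each side, with slopes $m/s$ and $1$. By the radial momentum equation, the limit of the pressure \eqref{p} does not depend on $y$. Hence $(m/s)^2=1+2T$, that is, $s=m/W$.

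The limit is thus independent of the sequence. This proves conditions (1) and (4) of Definition \ref{def}, with $h^2=2m/W$.
\end{proof}

\section{Regularity of the free boundary in the far wake}

Our solution is not known to be a minimizer or a viscosity solution. We therefore prove its regularity directly from the momentum equation, by a decay of the excess in the spirit of Allard \cite{Al}.

Let $q_0=\frac14\min\{1,W^2\}$. For $|q|\le q_0$ put $V_q=(1+2TN-2q)^{1/2}$ in $\{x>\ell\}$. For $X_0\in\Gamma$ with $x_0>\ell+1$, for small $r$, and for a unit vector $\nu$, define
\[
\cX(X_0,r;\nu,q)=\fint_{B_r(X_0)}\big|y_0^{-1}\nabla\psi-V_q\nu\big|^2dX.
\]

\begin{lemma}\label{decay}
There are $\rho\in(0,\frac14)$, $\e_0>0$ and $C$ with the following property. Suppose that $|q|\le q_0/2$, $\cX(X_0,r;\nu,q)\le\e\le\e_0$ and $r\le\e^2$. Then there are $\nu',q'$ such that
\[
|\nu'-\nu|+|q'-q|\le C\sqrt\e,\qquad\cX(X_0,\rho r;\nu',q')\le\e/2.
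\]
\end{lemma}

\begin{proof}
It suffices to verify the conclusion along a subsequence of any sequence with $\e\to0$. We omit the index, and assume that $\nu\to\nu_\infty$ and that $q$ converges.

{\bf Step 1.} For $Y\in B_1$ put
\[
\Psi(Y)=\frac{\psi(X_0+rY)-m}{ry_0},\qquad V=V_q(X_0+rY),\qquad\Lambda=\Psi/V.
\]
The function $V$ is locally constant off the rescaled curve, on which $\Psi=0$. Hence $\nabla(V^j\Psi)=V^j\nabla\Psi$ weakly for $j=\pm1$, and $\|\nabla\Lambda-\nu\|_{L^2}^2\le C\e$.

Since $\Psi$ has a zero on every circle around the origin, it is bounded in $H^1(B_1)$. It is locally bounded, because $|\Psi|$ is a subsolution. By Lemma \ref{holder}(1), $\Psi$ and $\Lambda$ are locally equicontinuous. Thus $\Lambda\to\nu_\infty\cdot Y$ locally uniformly. Consequently the rescaled curves accumulate only on the line $\{\nu_\infty\cdot Y=0\}$. For a subsequence, $V$ tends to a function $V_\infty$ which is constant on each side of this line.

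{\bf Step 2.} Let $\mathcal T(P)=\frac12(1+|P|^2)\mathrm{Id}-P\otimes P$. Since $p-q=\frac12(V^2-|\bu|^2)$, the momentum equation and \eqref{cacc} give
\begin{equation}\label{two}
\int V^2\,\mathcal T(\nabla\Lambda):\nabla\xi=O(r),\qquad\int V^2(\nabla\Lambda-\nu)\cdot\nabla(\eta\Lambda)=O(r),
\end{equation}
for $\xi,\eta$ bounded in $C_c^1(B_1)$. In the second formula we used $\int\nu\cdot\nabla(\eta V^2\Lambda)=0$.

Let $z=\nu\cdot Y+c_0$, where $|c_0|\le1$, and put $f=\Lambda-z$ and $F=\nabla f$. Then
\begin{equation}\label{Tnu}
\mathcal T(\nabla\Lambda)\nu=-F+\tfrac12|F|^2\nu-(F\cdot\nu)F.
\end{equation}
We take $\xi=\eta z\nu$ and add the two formulas in \eqref{two}. The linear terms cancel, and we obtain
\[
\int V^2\Big[\eta\big(\tfrac32|F|^2-(F\cdot\nu)^2\big)+fF\cdot\nabla\eta+z\nabla\eta\cdot\big(\tfrac12|F|^2\nu-(F\cdot\nu)F\big)\Big]=O(r).
\]
Therefore, for $\eta\ge0$,
\begin{equation}\label{cac2}
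\int\eta|F|^2\le C\int\big(|f||F|+|z||F|^2\big)|\nabla\eta|+O(r).
\end{equation}
This holds for every choice of $\nu$, $q$ and $c_0$.

{\bf Step 3.} Choose $c_0$ so that $f$ has mean zero; then $c_0\to0$. For a subsequence, $f/\sqrt\e\to f_\infty$ weakly in $H^1(B_1)$. The convergence is in $C^1_{loc}$ off the line, since $\Delta f=O(r)$ there. By \eqref{Tnu} and \eqref{two} with $\xi=\eta\nu$, we have $\Div(V_\infty^2\nabla f_\infty)=0$. By reflection, $f_\infty$ is smooth up to the line from each side, and
\[
f_\infty=\alpha_0+\alpha_1\nu_\infty^\perp\cdot Y+\alpha_2V_\infty^{-2}\,\nu_\infty\cdot Y+f_*.
\]
Here $|\alpha_j|\le C$, and $|f_*|+|Y||\nabla f_*|\le C|Y|^2$ in $B_{1/2}$.

Let $\nu'$ be the unit vector along $\nu+\sqrt\e\alpha_1\nu^\perp$, and put $q'=q-\sqrt\e\alpha_2$ and $c_0'=c_0+\sqrt\e\alpha_0$. Then $V_{q'}=V\big(1+\sqrt\e\alpha_2V^{-2}+O(\e)\big)$. So the function $f'$ formed with the new parameters satisfies $f'/\sqrt\e\to f_*$, in the same sense as before.

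We apply \eqref{cac2} to $f'$, with a cutoff function between $B_\rho$ and $B_{2\rho}$, and divide by $\e$. The right side converges, because the weight $|z|$ vanishes on the line in the limit. It follows that
\[
\limsup\ \e^{-1}\cX(X_0,\rho r;\nu',q')\le C\rho^2.
\]
The constant does not depend on $\rho$ or on the sequence. We fix $\rho$ with $C\rho^2<\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Fix a small $\e$ and put $r_0=\e^2$. The translates of $\psi$ converge strongly in $H^1_{loc}$, so $\cX(X_0,r_0;e_2,0)\le\e$ for all $X_0\in\Gamma$ with $x_0$ large. Iterating Lemma \ref{decay}, we find $\alpha\in(0,1)$, $\nu(X_0)$ and $q(X_0)$ such that
\[
|\nu(X_0)-e_2|\le C\sqrt\e,\qquad\cX(X_0,r;\nu(X_0),q(X_0))\le C\e(r/r_0)^{2\alpha}\quad\text{for }r\le r_0.
\]
Comparing this for two centres shows that $\nu$ is $C^\alpha$ on this part of $\Gamma$.

By Step 1 of the lemma, a chord of $\Gamma$ from $X_0$ of length at most $r_0/4$ makes a small angle with $\nu(X_0)^\perp$, and this angle tends to zero with the length. For large $x$, $\Gamma$ lies in the strip $|y-h|<r_0/16$ and meets every vertical line. It is therefore a $C^{1,\alpha}$ graph with normal $\nu$. Since $\e$ is arbitrary, $k'\to0$. The Schauder estimates give the regularity of $\psi$ on each side.
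\end{proof}

\section{The free boundary near the rim}

We combine a monotonicity formula of Weiss type \cite{We} with the balance of angular momentum about $A$ in the meridian plane. If $N$ were bounded, the first would make the flow almost homogeneous, and the second excludes this. The use of the Beurling transform in Step 1 also appears in \cite{DHN}, for stationary solutions of the plane Bernoulli problem.

\begin{proof}[Proof of Theorem \ref{rim}]
Suppose that $H=\frac12+TN$ is bounded near $A$. Write $B_r=B_r(A)$. In $\Pi$ the momentum equation reads
\begin{equation}\label{stress}
\Div\big(y(\bu\otimes\bu+p\,\mathrm{Id})\big)=pe_2+Tye_1\,\mathcal H^1\lfloor S_0.
\end{equation}

{\bf Step 1.} We claim that, for small $r$,
\begin{equation}\label{log}
\int_{B_r}|\bu|^2dX\le Cr^2\log(1/r).
\end{equation}
Put $\mathsf Q=y(u-iv)^2$. In complex notation, \eqref{stress} becomes
\[
\bar\p\mathsf Q=-2\p(yH)-ip+Ty\,\mathcal H^1\lfloor S_0,\qquad|p|\le C(1+|\mathsf Q|).
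\]
Near $A$, the function $\mathsf Q$ is therefore a sum of four terms. The first is holomorphic. The second is the Beurling transform of a bounded function, and it lies in $BMO$. The third is a Cauchy integral over a segment, and it is $O(|\log|X-A||)$. The fourth is the Cauchy transform of a localization of $p$.

Starting from $\mathsf Q\in L^1_{loc}$, two iterations give $\mathsf Q\in L^j_{loc}$ for all $j<\infty$. Hence the fourth term is bounded. The mean modulus of a $BMO$ function over $B_r$ is $O(\log(1/r))$, and \eqref{log} follows.

{\bf Step 2.} In polar coordinates about $A$, write $t=\log(1/r)$ and $\psi-m=rf(t,\theta)$. Every small circle meets $\Gamma$, so \eqref{log} gives
\begin{equation}\label{grow}
\int_t^{t+1}\!\!\int(f^2+f_t^2+f_\theta^2)\,d\theta dt'\le Ct.
\end{equation}
Set
\[
M=\int f^2d\theta,\qquad\mathcal J=\frac1{r^2}\int_{B_r}|\nabla\psi|^2dX,\qquad\bar H=\frac1{r^2}\int_{B_r}H\,dX.
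\]
These functions are locally absolutely continuous in $t$, and
\[
\mathcal J'=2\mathcal J-\int\big((f-f_t)^2+f_\theta^2\big)d\theta,\qquad\bar H'=2\bar H-\int H\,d\theta.
\]

Let $\cR$ denote any function with $\int_t^{t+1}|\cR|\le Cte^{-t}$. We test \eqref{stress} on $B_r$ with the dilation field $X-A$ and with the rotation field $(1-y,x)$. The force on $S_0$ contributes nothing in the first case, and $Tr^2/2+O(r^3)$ in the second. We also use \eqref{cacc} on $B_r$. By \eqref{grow}, replacing $y$ by $1$ and dropping $pe_2$ produces errors $r^2\cR$. Thus, for almost every $t$,
\begin{gather}
\int\big(f_\theta^2-(f-f_t)^2\big)d\theta=2\bar H'+\cR,\label{dil}\\
\int f_tf_\theta\,d\theta=\frac T2+\cR,\label{rot}\\
\mathcal J=M-\tfrac12M'+\cR.\label{dir}
\end{gather}

{\bf Step 3.} Let $\mathcal W=\mathcal J-M+2\bar H$. From \eqref{dil} and \eqref{dir} we obtain
\[
\mathcal W'=-2\int f_t^2\,d\theta+\cR,\qquad M'=4\bar H-2\mathcal W+\cR.
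\]
If $\int^\infty\!\int f_t^2\,d\theta dt$ were infinite, then $\mathcal W\to-\infty$. Since $\bar H$ is bounded, this would give $M(t)/t\to\infty$, contrary to \eqref{grow}. So this integral is finite.

On the other hand, \eqref{rot}, \eqref{grow} and the Cauchy--Schwarz inequality give
\[
\int_j^{j+1}\!\!\int f_t^2\,d\theta dt\ge\frac{cT^2}j
\]
for all large integers $j$. The sum over $j$ diverges. This contradiction proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} W. K. Allard, On the first variation of a varifold, {\it Ann. of Math.} 95 (1972), 417--491.

\bibitem{ACF1} H. W. Alt, L. A. Caffarelli, A. Friedman, Variational problems with two phases and their free boundaries, {\it Trans. Amer. Math. Soc.} 282 (1984), 431--461.

\bibitem{ACF2} H. W. Alt, L. A. Caffarelli, A. Friedman, Jets with two fluids. I. One free boundary, {\it Indiana Univ. Math. J.} 33 (1984), 213--247.

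\bibitem{Be} A. Betz, Das Maximum der theoretisch m\"oglichen Ausn\"utzung des Windes durch Windmotoren, {\it Z. gesamte Turbinenwesen} 26 (1920), 307--309.

\bibitem{Co} J. T. Conway, Exact actuator disk solutions for non-uniform heavy loading and slipstream contraction, {\it J. Fluid Mech.} 365 (1998), 235--267.

\bibitem{De} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, {\it J. Amer. Math. Soc.} 4 (1991), 553--586.

\bibitem{DHN} G. De Philippis, J. Hirsch, M. Nahon, Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems, arXiv:2609.12180.

\bibitem{Fr} R. E. Froude, On the part played in propulsion by differences of fluid pressure, {\it Trans. Inst. Naval Architects} 30 (1889), 390--405.

\bibitem{GP} M. D. Greenberg, S. R. Powers, {\it Nonlinear actuator disk theory and flow field calculations, including nonuniform loading}, NASA Contractor Report, 1970.

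\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen, O. Martio, {\it Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem{vK} G. A. M. van Kuik, {\it The Fluid Dynamic Basis for Actuator Disc and Rotor Theory}, IOS Press, 2018.

\bibitem{LS} J. Leray, J. Schauder, Topologie et \'equations fonctionnelles, {\it Ann. Sci. \'Ecole Norm. Sup.} 51 (1934), 45--78.

\bibitem{LX} J.-G. Liu, Z. Xin, Convergence of vortex methods for weak solutions to the 2-D Euler equations with vortex sheet data, {\it Comm. Pure Appl. Math.} 48 (1995), 611--628.

\bibitem{MS} D. Meyer, C. Seis, Steady ring-shaped vortex sheets, arXiv:2409.08220.

\bibitem{Ra} W. J. M. Rankine, On the mechanical principles of the action of propellers, {\it Trans. Inst. Naval Architects} 6 (1865), 13--39.

\bibitem{SS} G. H. Schmidt, J. A. Sparenberg, On the edge singularity of an actuator disk with large constant normal load, {\it J. Ship Res.} 21 (1977), 125--131.

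\bibitem{Sc} S. Schochet, The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation, {\it Comm. Partial Differential Equations} 20 (1995), 1077--1104.

\bibitem{Sp} P. R. Spalart, On the simple actuator disk, {\it J. Fluid Mech.} 494 (2003), 399--405.

\bibitem{We} G. S. Weiss, Partial regularity for weak solutions of an elliptic free boundary problem, {\it Comm. Partial Differential Equations} 23 (1998), 439--455.

\bibitem{Wu} T. Y. Wu, Flow through a heavily loaded actuator disc, {\it Schiffstechnik} 9 (1962), 134--138.

\end{thebibliography}

\end{document}
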